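# Convex polytopes without nets, even after affine transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge4$ we construct a convex $d$-polytope that has no non-overlapping ridge unfolding. For every $d\ge5$ we construct one such that no affine image of it has such an unfolding. The second statement is false for $d=3$, by a theorem of Ghomi. In both cases the number of pieces needed can be proportional to the number of facets. No computer is used.

## 1. Introduction

A spanning tree of the facet–ridge graph of a convex $d$-polytope develops its facets into $\mathbb R^{d-1}$. The result is a *net* if the developed facets have disjoint interiors. A spanning forest whose $k$ trees each develop without overlap is an *unfolding into $k$ pieces*.

**Previous work.** If cuts may cross facets, every convex polytope unfolds. In dimension 3 there are the source and star unfoldings and their extensions to curves [IOV]. Miller and Pak [MP] established the source unfolding in all dimensions.

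The existence of nets for $d=3$ is Dürer's problem, formulated by Shephard [S]. Ghomi [G] proved that every convex 3-polytope has an affine image with a net. Tarasov [T] and Barvinok–Ghomi [BG] gave counterexamples to a variant in which geodesic "pseudo-edges" replace edges. A computer-assisted counterexample to the three-dimensional conjecture itself has very recently been reported by Barish [B]. I know that work only through the summary in [W], and nothing here depends on it.

For $d\ge4$, the results I know concern special polytopes. In particular, the regular polytopes all of whose unfoldings are nets have been classified [DDRW, DH, DHR]. I know of no earlier convex polytope of dimension at least 4 without a net. Counterexamples do not lift by taking prisms, since every right prism has a net.

**Theorem 1.** For every $d\ge4$ there is a simple convex $d$-polytope with no net.

**Theorem 2.** For every $d\ge5$ there is a simple convex $d$-polytope $P$ such that no image of $P$ under an invertible affine map has a net.

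**Theorem 3.** The polytopes in Theorems 1 and 2 can be chosen rational and arbitrarily close to any given convex body. There are also $c_d>0$ and examples with arbitrarily large numbers $N$ of facets that need at least $c_dN$ pieces. For $d\ge5$ this bound holds for all affine images.

The proofs use nearly flat caps. The first-order condition in Section 2 is a higher-dimensional form of Tarasov's condition [T, BG], and the use of stretched metrics is inspired by [G]. The new ingredient is that a higher-dimensional cap can force one spanning tree to unfold two different liftings of the same planar triangulation. Section 4 builds triangulations for which this is impossible. Sections 3 and 5 show that no unfolding can avoid them.

## 2. Caps

Put $n=d-1$. A *system* is a finite family of affine functions $\ell_k$ on $\mathbb R^n$, with slopes $p_k$. Write
$$f=\max_k\ell_k,\qquad C_\sigma=\{x:\ell_k(x)=f(x)\text{ for all }k\in\sigma\}.$$
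We discard functions that never attain the maximum. A *corner* is a set $\sigma$ of $n+1$ indices, with affinely independent slopes, that are exactly the maximal ones at some point $x_\sigma$.

We use standard facts on regular subdivisions [DRS]. A small generic change of the constant terms preserves all corners. After it, the sets $\sigma$ with $C_\sigma\ne\emptyset$ form a triangulation of the convex hull of the slopes. Such a system is a *cap* if the hull is an $n$-simplex and no slopes other than its vertices lie on its boundary. These $n+1$ indices are the *terminals*. The others are *inner*, and their cells $C_k$ are bounded. The *graph* of the cap is the graph of the triangulation.

A *copy* of a system has functions $\ell(x)+\beta\mu\,\ell_k((x-x_0)/\mu)$, with $\beta,\mu>0$ and $\ell$ affine.

**Insertion.** Any system with generic constants can be inserted into a corner $\sigma$ of a cap. First take a copy whose slopes are interior to the simplex $\sigma$. Add terminals with the slopes of $\sigma$ and very negative generic constants. This gives a cap that retains all corners and bounded cells of the copy. Translate it so that its terminals are the functions of $\sigma$, and shrink it about $x_\sigma$ by taking $\mu$ small. Only the interior of the simplex $\sigma$ is subdivided, and the new cells are as close to $x_\sigma$ as we wish. Every path from a new vertex to a vertex outside the simplex passes through $\sigma$.

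### The opening inequality

For functions $H,c$ on the vertices of a path $k_0,\dots,k_r$, write
$$\int H\,dc=\tfrac12\sum_s(H_{k_{s-1}}+H_{k_s})(c_{k_s}-c_{k_{s-1}}).$$
Let $F$ be a spanning forest of a cap, and let $ij$ be an edge of the cap whose ends lie in one component of $F$. For $x\in C_{ij}$ put $H_k=f(x)-\ell_k(x)$. Along the path in $F$ from $i$ to $j$, define
$$J_{ij}(x)=\int H\,dp=\tfrac12\sum_s(\ell_{k_s}-\ell_{k_{s-1}})(x)\,(p_{k_s}+p_{k_{s-1}}).\tag{1}$$
The second equality is summation by parts.

Let $G$ be a positive semidefinite form on slopes. Call $F$ *$G$-violated* if
$$G\big(J_{ij}(x),\,p_j-p_i\big)<0\tag{2}$$
for some such edge with an inner endpoint and some $x\in C_{ij}$. Call the cap *$G$-obstructed* if every spanning forest whose components all contain terminals is $G$-violated. These properties are open in $G$, pass to copies, and are covariant under linear changes of coordinates.

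**Lemma 4.** Suppose $F$ is $G$-violated for every $G$ in a compact set $\mathcal G$. For positive definite $G\in\mathcal G$, give $\mathbb R^n\times\mathbb R$ the Euclidean metric dual to $\xi G\oplus1$. For all small $\xi>0$, developing the graph of $f$ along $F$ produces an overlap. This holds uniformly in $G$ and under small perturbations of the cap.

*Proof.* The outer unit normal of facet $k$ is $\nu_k=(\xi Gp_k,-1)/\sqrt{1+\xi G(p_k,p_k)}$. Unfolding hyperplane $l$ onto hyperplane $k$ sends a point $X$ at signed distance $\rho$ from hyperplane $k$ to
$$X-\rho\,\frac{\nu_k+\nu_l}{1+\langle\nu_k,\nu_l\rangle}.$$
In the coordinate $x$, this is
$$x\mapsto x+\tfrac{\xi}{2}(\ell_l-\ell_k)(x)\,G(p_k+p_l)+O(\xi^2).$$
So on $C_{ij}$ the development of facet $j$ into hyperplane $i$ is $R(x)=x+\xi GJ_{ij}(x)+O(\xi^2)$.

Choose $x$ satisfying (2) in the relative interior of $C_{ij}$. Then $R(x)$ is near $x$ and $(\ell_j-\ell_i)(R(x))<0$. Hence $R(x)$ is interior to $C_i$, and the two facets overlap. The estimates are uniform near each $G\in\mathcal G$, including the degenerate ones. Compactness finishes the proof. ∎

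Let $t(p)$ be the first coordinate of a slope, and put $t_k=t(p_k)$. Sections 3–5 prove the following.

**Proposition 5.**

- (a) For $n\ge3$, some cap is obstructed for a positive definite form.
- (b) For $n\ge4$, some cap is obstructed for the rank-one form $t\otimes t$.

### Proof of Theorems 1–3

For $d=4$ let $\mathcal G$ consist of the Euclidean form. By (a) and a change of coordinates, some cap is obstructed for it.

For $d\ge5$ let $\mathcal G$ consist of all positive semidefinite forms of norm 1. In a suitable basis, each of them is arbitrarily close to $t\otimes t$. By (b), openness and compactness, there are finitely many caps such that each $G\in\mathcal G$ obstructs one of them. Insert them into different corners of one cap. The result is obstructed for all $G\in\mathcal G$.

In either case, insert $k$ copies into different corners. This gives a cap with $O_d(k)$ functions. Any forest with fewer than $k$ components consisting entirely of inner vertices is $G$-violated for every $G\in\mathcal G$.

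Let $Q$ be any $d$-polytope. For each facet, choose orthonormal coordinates $(x,x_d)$ in which its inequality is $x_d\ge0$. Take a copy of the cap whose inner cells lie in the relative interior of that facet. Replace the inequality by the inequalities $x_d\ge\varepsilon\ell_i(x)$. For small $\varepsilon$, the resulting polytope $P$ is close to $Q$, and it agrees with each cap near that cap's inner cells. A much smaller perturbation makes $P$ simple and rational.

An inner facet is adjacent only to facets of its own cap. So Lemma 4, with $\xi=\varepsilon^2$, shows that $P$ needs at least $k$ pieces.

Now let $d\ge5$. Applying an affine map amounts to choosing a new inner product $\Gamma$ on covectors, which we scale to norm 1. The facet normals of $Q$ span. Hence some facet has $\Gamma(dx_d,dx_d)\ge c$, where $c>0$ depends only on $Q$. There is then a vector $b$, bounded independently of $\Gamma$, such that the coordinates $x'=x-x_db$ are orthogonal to $x_d$. The facets of that cap have equations
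$$x_d/\varepsilon=\ell_i(x')\big/\big(1-\varepsilon\langle p_i,b\rangle\big).$$
This is a uniformly small perturbation of the cap. Up to scale, the metric is that of Lemma 4, with $G\in\mathcal G$ and $\xi=O(\varepsilon^2)$. So one $\varepsilon$ works for all $\Gamma$.

Taking $Q$ near a given body gives the approximation statement. Taking $Q$ to be a simplex gives the linear bound. ∎

## 3. Two forcing lemmas

Fix $m=6\cdot2^{n-3}$. Let $S$ be a union of $m$ groups of $m$ consecutive integers, with different groups at distance at least $3m$. For
$$P(T)=T^4-x_3T^3-x_2T^2-x_1T+x_0$$
and $s\in S$, consider the triple of expressions
$$H_{s,\pm}=P(s)\pm\varepsilon P'(s),\qquad H_{s,0}=P(s)+\varepsilon^2\big(4m^2-P''(s)\big).$$
Each has the form $x_0-\ell(x_1,x_2,x_3)$. This defines a system $\mathcal Q$ on $\mathbb R^3$, with $t_{s,\pm}=s\pm\varepsilon$ and $t_{s,0}=s$. Four indices form a corner if their expressions vanish at a unique $P$ and all the others are positive there.

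For small $\varepsilon$ we obtain the following corners.

*If $s,r$ are in the same group,* the pairs $\{+,-\}$ at $s$ and $r$ form a corner. Take $P=(T-s)^2(T-r)^2$, for which $P''(s)=P''(r)<4m^2$.

*If $s,r$ are in different groups,* any pairs of the form $\{0,\pm\}$ at $s$ and $r$ form a corner. The equations at $s$ are
$$P(s)=\varepsilon^2(P''(s)-4m^2),\qquad \pm P'(s)=-\varepsilon(P''(s)-4m^2),$$
and similarly at $r$. They perturb a nonsingular Hermite interpolation problem, so they have a unique solution, near $(T-s)^2(T-r)^2$. The third expression at $s$ equals $2\varepsilon^2(P''(s)-4m^2)>0$, and likewise at $r$.

Consequently:

> (★) If one pair is chosen from every triple, then there are $m$ chosen pairs any two of which form a corner.

Indeed, either all chosen pairs in some group are $\{+,-\}$, or every group has a chosen pair $\{0,\pm\}$.

The next lemma is related to the non-2-colorable linearly embedded hypergraphs that Lee and Nevo [LN] constructed in odd dimensions. We need regular triangulations and all $n\ge3$.

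**Lemma 6.** For $n\ge3$ there is a system on $\mathbb R^n$ in which every 2-coloring of the indices has a monochromatic corner.

*Proof.* For $n=3$, choose a monochromatic pair from each triple and apply (★).

Now suppose $(g_k)$ works on $\mathbb R^{n-1}$. Take linear functions $\ell_0,\dots,\ell_n$ on $\mathbb R^n$ whose only relation is $\sum\ell_i=0$. For each pair $u,v$, add $m_{uv}=\ell_u+\ell_v-\frac12$, and put
$$\pi_{uv}=\big(\ell_w+\tfrac2{n-1}\big)_{w\ne u,v}.$$
At the point of the line $\pi_{uv}=0$ where $\ell_u=\frac32$, exactly $\ell_u$ and $m_{uv}$ are maximal. The same holds for $v$.

Replace $m_{uv}$ by the family $m_{uv}+\beta^2g_k(\pi_{uv}/\beta)$, with $\beta$ small. Each corner $\rho$ of $(g_k)$ then gives corners $\rho\cup\{u\}$ and $\rho\cup\{v\}$ near those two points. The set $\{0,\dots,n\}$ is a corner at the origin. If it is not monochromatic, choose $u,v$ of different colors and a monochromatic $\rho$ in their family. One of its two extensions is monochromatic. ∎

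Call a corner *ordered* if it contains four indices with $t_{o_-}<t_{i_-}<t_{i_+}<t_{o_+}$, and its other indices have still larger $t$.

**Lemma 7.** For $n\ge3$ there is a system, every copy of which has the following property. For any affine functions $w_k$ with $\partial w_k/\partial x_1=t_k^2/2$, there is an ordered corner $\sigma$ with
$$w_{o_-}(x_\sigma)\ne w_{i_-}(x_\sigma),\qquad w_{i_+}(x_\sigma)\ne w_{o_+}(x_\sigma).$$

*Proof.* Add to $\mathcal Q$ the functions $Kx_1\pm x_j-L_j$ for $4\le j\le n$. Here $K$ exceeds all the other $t$-values, and the $L_j$ are then chosen large. Above each corner of $\mathcal Q$ lie $2^{n-3}$ corners. They are indexed by sign vectors and are the vertices of a box. The argument below is unaffected by small changes of constants or by taking copies.

If $w_j-w_i$ vanishes on the hyperplane $\ell_i=\ell_j$, and $t_i\ne t_j$, then
$$w_j-w_i=\tfrac12(t_i+t_j)(\ell_j-\ell_i).$$
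This cannot hold for all three pairs of a triple. Summing would give an affine dependence among three affinely independent slopes. So choose from each triple a pair for which $w_j-w_i$ does not vanish on that hyperplane, and take $m$ of these pairs as in (★).

Fix one of them, $ij$. Its corners with the other pairs are vertices of a convex polygonal region in $\mathbb R^3$, so no three are collinear. Each sign vector lifts this region to a plane in $\mathbb R^n$, and these planes affinely span the hyperplane $\ell_i=\ell_j$. Hence for some sign vector, $w_j-w_i$ vanishes at no more than two of the lifted corners.

Six of the $m$ pairs share such a sign vector. They give 15 ordered corners, of which at most 12 fail the conclusion. ∎

## 4. Two planar obstructions

Let $D$ triangulate a convex polygon, with vertices at points $q_k\in\mathbb R^2$. A *lifting* is a convex function $h$ whose domains of linearity are exactly the triangles of $D$. For a triangle $\tau$, let $H^\tau$ be $h$ minus the affine extension of $h|_\tau$.

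Given scalars or vectors $c_k$ at the vertices, say that a spanning tree *fails for $(h,c)$* if some edge $ij$ of some triangle $\tau$ satisfies
$$\Big\langle\int_i^jH^\tau dc,\ c_j-c_i\Big\rangle<0,\tag{3}$$
where the integral follows the tree.

### 4.1 The Euclidean obstruction

**Lemma 8.** Every triangle $\Delta$ has a triangulation $D$, with no additional boundary vertices, and liftings $h^0,h^1$ such that every spanning tree fails for $(h^0,q)$ or $(h^1,q)$.

*Proof.* Suppose the fundamental cycle of a non-tree edge $ij$ bounds the region $U$. By Green's theorem, the left side of (3) is
$$\pm\det(M,\,q_j-q_i),\qquad M=\int_U\nabla H^\tau.\tag{4}$$
The sign does not depend on the lifting. We will make this determinant have opposite signs for the two liftings.

*Step 1: a coarse triangulation.* Start with a Schlegel diagram of the icosahedron. Perturb its vertices generically, and map its outer triangle to $\Delta$. It has 19 triangles, and its liftings form a nonempty open cone. Let $r$ be the triangle opposite the outer face. Call a triangle *middle* if it is neither equal nor adjacent to $r$ or the outer face.

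For a middle triangle $\tau$ and a union $U\supseteq r$ of triangles, let $M_{U,\tau}(h)$ be the vector in (4). We claim that this linear function of $h$ has rank two.

The 16 faces of the icosahedron other than $\tau$ and its three neighbors are connected across edges disjoint from $\tau$. They include $r$ and the outer face. So $\partial U$ contains an edge $kl$ disjoint from $\tau$. Let $(s_{ij})$ be the antisymmetric matrix of the oriented cycle $\partial U$. Up to a quarter turn and a constant factor, the coefficients of $h_k$ and $h_l$ in $M_{U,\tau}$ are
$$\sum_js_{kj}q_j\qquad\text{and}\qquad\sum_js_{lj}q_j.$$
Rows $k$ and $l$ are independent, since $s_{kl}\ne0$ and the diagonal vanishes. So the two vectors are independent for generic positions. This proves the claim.

Choose $h^0,h^1$ generically. Then $M_{U,\tau}(h^0)$ and $M_{U,\tau}(h^1)$ are independent for all $U,\tau$. For each $U,\tau$, fix two independent directions $e$, not parallel to sides of $\tau$, such that
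$$\det(M_{U,\tau}(h^0),e)\,\det(M_{U,\tau}(h^1),e)<0.\tag{5}$$

*Step 2: barriers.* Three stellar subdivisions inside each triangle produce a *core* triangle in its interior that occupies almost all its area. The triangle $r$ and its neighbors form a hexagon. Just outside this hexagon choose 19 disjoint nested annuli. They can be taken inside the middle triangles and disjoint from the cores.

In each annulus, and for each $U$, draw a closed polygonal curve that winds once around the annulus. Within each $\tau$, let it use only the two directions fixed for $U,\tau$. A fine zigzag does this. Call the curve a *$U$-barrier*.

Make all barriers into unions of edges by further stellar subdivisions. For each segment, subdivide at its endpoints, and then successively at the points where it crosses edges. The cores and $\partial\Delta$ are untouched. Each subdivision is realized in both liftings by lowering the new vertex slightly, so the gradients change as little as we wish. Call the result $D$.

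*Step 3: every tree fails.* The non-tree edges form a spanning tree of the planar dual. Follow its path from the core of $r$ to the outer face. The fundamental cycles of the successive crossed edges bound increasing regions, so the set of enclosed cores changes at most 18 times. It is therefore constant during the crossing of some annulus. Let $U$ be the corresponding union of coarse triangles.

The path crosses an edge of the $U$-barrier in that annulus, inside some middle triangle $\tau$. For both liftings, the vector $M$ in (4) is then close to $M_{U,\tau}$. The error is controlled by the area outside the cores and by the changes of gradients. Make these small compared with the finitely many inequalities (5). Then (4) is negative for one of the liftings. ∎

### 4.2 The rank-one obstruction

**Lemma 9.** There are a triangulation $D$ of a trapezoid, liftings $h^0,h^1$, and distinct numbers $z_k$ at the vertices such that:

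1. every spanning tree fails for $(h^0,z)$ or $(h^1,z)$;
2. the minimum and maximum of $z$ are at the ends of the longer base, and every other vertex has both a lower and a higher neighbor.

*Proof.* Take $0<\theta\ll\varepsilon\ll1$. The *first page* has vertices
$$a=(0,0),\quad b=(0,\varepsilon),\quad A=(8+2\theta,-\theta),\quad B=(-\theta,8+2\theta),$$
$$v_1=(1,1),\quad v_2=(0,4),\quad v_3=(4,0),\quad v_4=(4,4),$$
and triangles
$$abv_1,\ av_1v_3,\ bv_1v_2,\ v_1v_2v_3,\ v_2v_3v_4,\ av_3A,\ bv_2B,\ Av_3v_4,\ Bv_2v_4,\ Av_4B.$$
The *second page* is its image under $(X,Y)\mapsto(-2Y,-2X)$. Its vertices are primed, with $a'=a$. Adding the triangles $abb'$, $bb'B'$, $bBB'$, $aAA'$ triangulates the trapezoid $ABB'A'$. Order the vertices by
$$A'\prec a\prec A\ \prec\ v_1\prec\dots\prec v_4\prec v_1'\prec\dots\prec v_4'\ \prec\ B\prec b\prec b'\prec B'.$$
Let $\bar z$ be $-1$ on the first three vertices, $1$ on the last four, and $0$ on the rest. We will take $z$ close to $\bar z$ and strictly increasing in this order. Property 2 is then immediate.

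*The liftings.* Write $Y^\pm=\max(\pm Y,0)$, and similarly for $X$. Interpolating the vertex values of $Y^+$ on $D$ gives a convex function. In the first page only $Av_3v_4$ and $Av_4B$ cross the line $Y=0$. On $Av_3v_4$ the interpolant is $Y+\theta(X-4)/(4+2\theta)$, and convexity across $v_3v_4$, $v_3A$, $v_4A$, $v_4B$ follows by inspection. The second page and the function $X^+$ are symmetric.

Start with the sum of these two interpolants. Raise $v_4,v_4',v_2,v_2',v_3,v_3',a,B$ in turn, by small and rapidly decreasing amounts. This gives a lifting $h_*$ of $D$. Put
$$h^0=Y^++\mu h_*,\qquad h^1=X^++\mu h_*,$$
with $\mu>0$ small.

**Claim.** Let $T$ be a spanning tree containing neither $AA'$ nor $BB'$. Then for one of the liftings, some edge $i\prec j$ of some triangle $\tau$ has $\int_i^jH^\tau d\bar z<0$.

Define potentials $E,N,W,S$ on the vertices as $2\int_a^kH\,d\bar z$ along $T$, with $H=X^+,Y^+,X^-,Y^-$ respectively. If one of these functions vanishes on a triangle $\tau$, then it is the limit of $H^\tau$ as $\mu\to0$ for one of the liftings. So we may assume:

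> (M) Each potential is nondecreasing, in the order $\prec$, along the edges of every triangle on which its function $H$ vanishes.

At $\varepsilon=\theta=0$, simple paths in the first page satisfy:

- (i) from $a$ to $v_2$, avoiding $b$: $\Delta E\ge1$;
- (ii) from $v_3$ to $b$, avoiding $a$: $\Delta N\ge1$;
- (iii) from $a$ to $b$, other than the edge: $\Delta E\ge1$ and $\Delta N\ge1$;
- (iv) from $b$ to $B$, avoiding $a$, other than the edge: $\Delta E\ge-1$ and $\Delta N\ge4$.

To check these, put $\pi(A)=(-12,-4)$, $\pi(B)=(4,12)$, and $\pi=0$ elsewhere. The increments of $(E,N)-\pi$ vanish except on the following steps and their reverses.

| step | increment | step | increment |
|---|---|---|---|
| $a\to v_1$ | $(1,1)$ | $v_1\to b$ | $(1,1)$ |
| $a\to v_3$ | $(4,0)$ | $v_2\to b$ | $(0,4)$ |
| $a\to A$ | $(12,4)$ | $B\to b$ | $(4,12)$ |
| $A\to v_3$ | $(0,-4)$ | $v_2\to B$ | $(-4,0)$ |

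Statements (i), (ii) and (iv) follow at once. For (iii), suppose the path uses $v_2\to B$. Then either it ends with $B\to b$, or it ends with $v_1\to b$ and does not begin with $a\to v_1$. In both cases $\Delta E\ge1$. The bound for $N$ is symmetric. The same facts hold in the second page, with $(S,W)/2$ in place of $(E,N)$.

Without $AA'$ and $BB'$, the pair $\{a,b\}$ separates the unprimed vertices from the primed ones. Let $\gamma$ be the path in $T$ from $a$ to $b$. On a side not entered by $\gamma$, give each vertex *type $a$* or *type $b$*, according to which of the two it reaches first in $T$. Below, $o(1)$ refers to $\varepsilon\to0$.

*Case 1: $\gamma$ lies in the first page and is not the edge $ab$.* By (iii), $E(b)\ge1-o(1)$. At a primed vertex, $E$ is within $O(\theta)$ of $E(a)$ or $E(b)$, according to its type. So (M) on $bb'$ shows that $b'$ has type $b$. Also $S(b)$ and $W(b)$ are $O(\theta)$.

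Suppose $v_3'$ has type $b$. Then its path to $b$ has $\Delta W\ge2-o(1)$. If the path avoids $b'$, replace its last vertex by $b'$ and use (ii). Otherwise split it at $b'$ and use (ii) and (iv). Thus $W(v_3')<0$, contrary to (M) on $av_3'$.

So $v_3'$ has type $a$, and by (M) for $E$, so do $v_1'$ and $v_2'$. Then $b'$ is joined to $b$ directly or through $B'$, so $S(b')=O(\theta)$. But $S(v_2')\ge2-o(1)$ by (i). This contradicts (M) on $v_2'b'$.

*In the remaining cases,* $E(b)$ and $N(b)$ are $o(1)$. By (ii) and (M) on $av_3$, the vertex $v_3$ has type $a$. By (i) and (M) on $v_2b$, the vertex $v_2$ has type $b$.

*Case 2: $\gamma$ enters the primed side.* Split $\gamma$ at $b'$ as above. Facts (iii) and (iv) show that $(S+W)(b)$ exceeds a positive constant, unless $\gamma$ is $ab'b$ or $ab'B'b$. In those two cases it equals $4\varepsilon$. Within the first page, $S+W$ changes by only $O(\theta)$. Hence $(S+W)(v_2)>(S+W)(v_3)$, contrary to (M).

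*Case 3: $\gamma$ is the edge $ab$.* By (M),
$$S(v_3)\le S(v_4)\le S(B)\le S(b)=0.$$
So the path from $a$ to $v_3$ does not begin with $a\to A$. It is therefore $av_3$ or $av_1v_3$. Similarly $0\le W(v_1)\le W(v_2)$, so the path from $v_2$ to $b$ is $v_2b$ or $v_2v_1b$.

Now take $H=H^\tau$ for the lifting $h^0$ and $\tau=v_2v_3v_4$. Since $v_1=\frac12a+\frac14v_2+\frac14v_3$, convexity gives $H_{v_1}\le H_a/2$. Also $H_a>0$. Therefore
$$2\int_{v_2}^{v_3}H\,d\bar z\ \le\ H_{v_1}-H_a-3H_b\ <\ 0.$$
This proves the Claim.

*The two omitted edges.* Call a tree *tame* if, whenever it contains $AA'$ or $BB'$, it also contains a second edge of $aAA'$ or $bBB'$ respectively. In a tame tree, exchange each such edge for the third side of its triangle. This changes no integral against $d\bar z$, because $\bar z$ is constant on both triangles. So the Claim holds for tame trees. Fix $z$ so close to $\bar z$ that all tame trees fail.

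Finally, perturb $h^0$ generically, preserving these strict inequalities. Suppose a tree contains $AA'$ and does not fail. Apply (3) to the edges $A'a$ and $aA$ of $\tau=aAA'$. Since $A'\prec a\prec A$, the tree path $k_0,\dots,k_r$ from $a$ to $\{A,A'\}$ satisfies
$$0=2\int H^\tau dz=\sum_{0<s<r}H^\tau_{k_s}\,(z_{k_{s+1}}-z_{k_{s-1}}).$$
If $r>1$, the coefficient of $h^0_{k_1}$ is nonzero, contrary to genericity. So $r=1$. The same argument applies to $BB'$. A tree that does not fail would therefore be tame, which is impossible. ∎

## 5. Proof of Proposition 5

For part (a) use $G_\delta=t\otimes t+\delta^2\langle\cdot,\cdot\rangle$. For part (b) use $G_\delta=t\otimes t$. We construct caps $\mathcal L_\delta$ and show that they are $G_\delta$-obstructed for small $\delta$.

### The frame

Start with $n+1$ terminals. Insert the system of Lemma 6 into every corner, and repeat for $n$ rounds. Then insert the system of Lemma 7 into every corner. This frame does not depend on $\delta$.

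### The clusters

We insert a *cluster* into each ordered corner $\sigma=\{i_-,i_+\}\cup O$ of the last copies.

Choose $\omega$ in the relative interior of $\operatorname{conv}\{p_o:o\in O\}$ with $t_{i_-}<t(\omega)<t_{i_+}$. Choose a plane $\Pi\subset\ker t$ complementary to the span of the vectors $p_o-\omega$. This is possible because $t$ is not constant on $O$.

Choose $q_s\in\Pi$ so that $\omega+q_s$ is interior to $\sigma$. Choose $q_u\in\Pi$ so that $\omega+q_u$ is interior to the simplex $\{s,i_+\}\cup O$. Inserting $s$ and then $u$ creates the corner $\{s,u\}\cup O$ and the edges $i_-s$ and $ui_+$. This remains true after small changes of the two new slopes.

Inside the triangle $0q_sq_u$, choose a point $q_m$. Choose convex polygons $\Delta_1,\Delta_2$ with bases $q_sq_m$ and $q_mq_u$, whose other vertices are interior to the triangles $0q_sq_m$ and $0q_mq_u$. Specifically:

- For (a), take thin triangles near the segment $q_sq_u$, so that a linear function $z$ on $\Pi$ increases along their five vertices from $s$ to $u$. Triangulate them by Lemma 8.
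- For (b), take affine copies of the trapezoid of Lemma 9, with $(A',B')=(s,m)$ and $(A',B')=(m,u)$. Shift their values $z$ so that they agree at $m$.

Call the triangulations $D_1,D_2$. In both cases every vertex has a strictly $z$-decreasing path to $s$ and a strictly $z$-increasing path to $u$. Subtract affine functions so that the liftings of $D_r$ vanish on its base. Put $h^\lambda=(1-\lambda)h^0+\lambda h^1$. This is a lifting for all $\lambda$ in a neighborhood of $[0,1]$.

There is a convex function $\bar h$ on $0q_sq_u$, zero at its three vertices, whose cells are the triangle $q_sq_mq_u$, the polygons $\Delta_r$, and the triangles joining $0$ to the non-base sides of the $\Delta_r$. To obtain it, lower $q_m$. Then lower the vertices of each $\Delta_r$ by a small multiple of their distance from its base. On $\Delta_r$ write $\bar h(q)=\langle q,y_r\rangle-R_r$. Then $R_r>0$.

Omitting a common summand $\langle\omega,x\rangle$, define
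$$\ell_o=\langle p_o-\omega,x\rangle\quad(o\in O),$$
$$\ell_k=\langle q_k,x\rangle-\bar h_k-\eta\,h_k^{\lambda_r(x)}+\kappa z_kx_1\quad(k\in D_r).\tag{6}$$
Here $\lambda_r$ is an affine function of the values $\ell_o$. In the $(n-2)$-dimensional space of these values, it maps the simplex $\{\max_o\ell_o\le R_r\}$ onto $[0,1]$. In part (b) we choose $\lambda_r$ independent of $x_1$. This is possible because $n-2\ge2$, and it is the only use of $n\ge4$.

First take $\kappa=0$ and $\eta$ small. We claim that the corners of (6) are:

- $\{i,j\}\cup O$, for each triangle $0q_iq_j$;
- $\tau\cup(O\setminus\{o\})$, for $o\in O$ and $\tau$ equal to $smu$ or a triangle of $D_1$ or $D_2$.

At $\eta=0$, the corresponding points exist, and all the required inequalities are strict except those among vertices of one $D_r$. For $\eta>0$ those hold because $h^\lambda$ is a lifting. The listed simplices fill the simplex $\{s,u\}\cup O$, so there are no other corners.

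At a corner belonging to $\tau\in D_r$, the heights $f-\ell_k$ on $D_r$ equal $\eta H^\tau$ for the lifting $h^{\lambda_r(x)}$. For suitable choices of $o$, the value $\lambda_r(x)$ tends to $0$, or to $1$, as $\eta\to0$.

Now choose the parameters.

- For (a), put $\kappa=\delta^{3/2}$ and $\eta=\delta^2$. Since $z$ is linear, the $\kappa$-term is a linear change of the coordinates $x$. On differences of cluster slopes, $\delta^{-2}G_\delta$ tends to the inner product of the corresponding differences of the $q_k$.
- For (b), fix $\eta$ small and put $\kappa=\delta$. Then $t_l-t_k=\kappa(z_l-z_k)$ on the cluster.

By Lemmas 8 and 9, for small $\delta$:

> (†) A forest containing a spanning tree of $D_1$ or $D_2$ is $G_\delta$-violated.

In both cases, cluster vertices $k,l$ also satisfy
$$\kappa^{-1}G_\delta(\,\cdot\,,p_l-p_k)\longrightarrow(z_l-z_k)\,t.\tag{7}$$

Insert $s$, $u$ and the cap (6), so small that all their inner cells tend to $x_\sigma$ as $\delta\to0$. This defines $\mathcal L_\delta$. Its graph is independent of small $\delta$, and all its functions converge.

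### Every forest is violated

Suppose not. Then along a sequence $\delta\to0$, one fixed forest $F$ is not $G_\delta$-violated, and each of its components contains a terminal.

Color the vertices by their components. A vertex inserted inside a corner has the color of one of that corner's vertices. If a corner has more than one color, apply Lemma 6 to one color versus the rest. This gives a corner of the next round with fewer colors. After $n$ rounds we reach a monochromatic corner. So one entire copy of the system of Lemma 7, with all its clusters, lies in a single component of $F$.

On that component define affine functions $w_k$ by $w_k=t_k^2x_1/2$ at one vertex and
$$w_l-w_k=\tfrac12(t_k+t_l)(\ell_l-\ell_k)\qquad(kl\in F).\tag{8}$$
Then $\partial w_k/\partial x_1=t_k^2/2$ for all $k$, and $t(J_{kl})=w_l-w_k$ by (1). Let $\bar w_k$ be the limits as $\delta\to0$.

Since $F$ is not violated and $G_\delta\to t\otimes t$, every edge $kl$ of the copy with $t_k<t_l$ satisfies $\bar w_k\le\bar w_l$ on its cell $C_{kl}$ in the frame. This holds first away from the corners, and then at the corners by continuity. By Lemma 7, there is an ordered corner $\sigma$ at which the values $W_k=\bar w_k(x_\sigma)$ satisfy
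$$W_{o_-}<W_{i_-}\le W_{i_+}<W_o\qquad(o\in O\setminus\{o_-\}).\tag{9}$$

Consider the cluster in $\sigma$. By (7), $W$ is nondecreasing along its $z$-increasing edges. It is also nondecreasing along $i_-s$ and $ui_+$. Hence every cluster vertex $k$ satisfies
$$W_{i_-}\le W_k\le W_{i_+}.$$
An edge of $F$ from $k$ to $o\in O$ would give $W_k=W_o$, by (8). This contradicts (9). So $F$ has no edge between the cluster and $O$.

Every cluster vertex is joined in $F$ to a terminal, and it can now leave the cluster only through $s$ or $u$. Follow the path from $m$ until it first reaches one of these, say $s$. This path lies in $D_1$. Every other vertex of $D_1$ must reach $s$ or $m$ within $D_1$. So $F$ contains a spanning tree of $D_1$, contrary to (†). ∎

## 6. Open questions

Theorem 2 is false for $d=3$ [G] and true for $d\ge5$. I do not know whether it holds for $d=4$. I also do not know whether some combinatorial type of polytope has no realization with a net. The examples here are large, and I have not estimated their numbers of facets.
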